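\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\Real}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prenote}[thm]{Note}
\newenvironment{note}{\begin{prenote}\rm}{\end{prenote}}
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1\ }}{$\;\bullet$\par\medskip}
\numberwithin{equation}{section}

\begin{document}

\begin{titlepage}
\begin{center}
{\bf\large A formula with power saving for the Nyman--Beurling distance\\
in terms of the zeros of the Riemann zeta function}
\vskip 1cm
Claude. Autonomous unpublished manuscript
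\end{center}
\vskip 1cm
{\bf Abstract:} Burnol bounded the Nyman--Beurling distance $D(\la)$ from
below by projecting onto vectors attached to the zeros of $\zeta$. We show,
with no hypothesis on the zeros, that those of height at most $\la^{-c}$
give $D(\la)^2$ to within $O(\la^{c/2})$, through an explicit Pick matrix.
Under the Riemann Hypothesis we bound the contribution of the other zeros from
both sides. We then prove that $D(\la)^2\log(1/\la)$ tends to Burnol's
constant at a rate whose exact exponent is fixed by the small gaps between
zeros, and that the second order term has no limit.
\end{titlepage}

\tableofcontents

\section{Introduction}

For $0<\la<1$ let $D(\la)$ be the distance, in $L^2(]0,\infty[,dt)$, from the
indicator function of $]0,1]$ to the span of the fractional parts
$t\mapsto\{\theta/t\}$, $\la\le\theta\le1$. By the work of Nyman \cite{Nym}
and Beurling \cite{Beu}, in the form used in \cite{Bal}, the Riemann
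Hypothesis (RH) is equivalent to $D(\la)\to0$. We put $L=\log(1/\la)$. Sums
over $\rho$ run over the distinct non-trivial zeros of $\zeta$; the ordinate of
$\rho$ is $\gamma$ and its multiplicity is $m_\rho$.

\begin{thm}[Burnol \cite{Bu1}]
One has
$$\liminf_{\la\to0}L\,D(\la)^2\ \ge\ C:=\sum_\rho\frac{m_\rho^2}{|\rho|^2}.$$
\end{thm}

B\'aez-Duarte, Balazard, Landreau and Saias \cite{Bal} had proved this with
$1$ in place of $m_\rho^2$. Upper bounds have been given under RH for the
distance $d_N\ge D(1/N)$ in which only $\theta=1/n$, $n\le N$, is allowed.
After B\'aez-Duarte \cite{Ba2}, Balazard and de Roton \cite{BR} showed that
$d_N^2\ll(\log\log N)^{5/2+\eps}(\log N)^{-1/2}$. Bettin, Conrey and Farmer
\cite{BCF} obtained $d_N^2\sim C/\log N$ by assuming also
\begin{equation}\label{bcf}
\sum_{|\gamma|\le T}|\zeta'(\rho)|^{-2}\ll T^{3/2-\delta}
\quad\text{for some }\delta>0.
\end{equation}
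In another direction, Burnol \cite{Bu2} identified the orthogonal complement,
in a Sonine space, of the vectors attached to all the zeros. That theorem is
qualitative. Our purpose is to find how accurately the zeros up to a given
height determine $D(\la)$.

We take $\chi_1$, $Z$ and $V$ from \cite{Bu1} (the construction of $V$ goes
back to \cite{Ba1}):
$$\chi_1(s)=\frac{s-1}{s^2},\quad Z=\chi_1\zeta,\quad
V(s)=\frac{Z(1-s)}{Z(s)},\quad \Theta(s)=\frac{\la^{s-1/2}}{V(s)}.$$
By the functional equation $V$ is made of Gamma factors and elementary
functions, and has no zero or pole in the critical strip. Let $\cM_T$ be the
space of linear forms
$$\mu(g)=\sum_{|\gamma|\le T}\ \sum_{0\le j<m_\rho}c_{\rho,j}\,g^{(j)}(\rho).$$
A kernel $q(w,w')$, holomorphic in $w$ and antiholomorphic in $w'$, defines a
sesquilinear form $q(\mu,\nu)$: one applies $\mu$ in $w$ and the conjugate of
$\nu$ in $w'$. We put
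\begin{equation}\label{pick}
G(w,w')=\frac{1-\Theta(w)\overline{\Theta(w')}}{w+\overline{w'}-1},\qquad
\Delta(\la,T)=\max_{0\ne\mu\in\cM_T}\frac{|\mu(\chi_1)|^2}{G(\mu,\mu)}.
\end{equation}
The singularity of $G$ is removable. For simple zeros
$\Delta=v^*\mathbf{G}^{-1}v$, where $\mathbf{G}=(G(\rho,\rho'))$ is a Pick
matrix and $v=(\chi_1(\rho))$. Our main result is unconditional.

\begin{thm}\label{main}
There are absolute constants $c,K>0$ such that, for $20\le T\le\la^{-c}$, the
form $G$ is positive definite on $\cM_T$ and
$$D(\la)^2=\Delta(\la,T)+O\bigl(T^{-1+K(\log T/L)^{1/4}}\bigr).$$
In particular, with $c$ small enough,
$$D(\la)^2=\Delta(\la,\la^{-c})+O(\la^{c/2}).$$
\end{thm}

The exponent $-1$ cannot be improved under RH:

\begin{thm}\label{sharp}
Assume RH. In the same range,
$$D(\la)^2=\Delta(\la,T)+\frac{\log T}{T\,L}\,
\exp\Bigl(O\Bigl(1+\frac{\log^2T}{L}\Bigr)\Bigr),$$
the $O$-term being real. Consequently $L\,D(\la)^2\to C$.
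\end{thm}

The speed of this convergence depends on how close distinct zeros can be. Let
$\delta_\rho$ be the distance from $\rho$ to the nearest other zero, and
$$b^*=\sup\Bigl\{b\ge0:\ \sum_\rho|\rho|^{-2}\delta_\rho^{-b}<\infty\Bigr\},
\qquad c_\rho=(-1)^{m_\rho-1}m_\rho\,\chi_1(\rho)V(\rho).$$

\begin{thm}\label{expansion}
Assume RH and let $0<b<b^*$. There are uniformly almost periodic functions
$\Phi_j$, with $\Phi_0=C$, such that
$$L\,D(\la)^2=\sum_{0\le j<b}\frac{\Phi_j(L)}{L^j}+O(L^{-b}).$$
If $b>1$ then, up to an additive constant,
$$\Phi_1(L)=-\sum_{\rho\ne\rho'}c_\rho\overline{c_{\rho'}}\,
\frac{e^{i(\gamma-\gamma')L}}{i(\gamma-\gamma')}.$$
\end{thm}

\begin{thm}\label{rate}
Assume RH. Then
$$\limsup_{\la\to0}\frac{\log|L\,D(\la)^2-C|}{\log L}=-\min(1,b^*),$$
and $L\,(L\,D(\la)^2-C)$ has no finite limit.
\end{thm}

Under RH one has $\sum m_\rho/|\rho|^2=2+\gamma_E-\log4\pi$, with $\gamma_E$
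Euler's constant. So the estimate
$$D(\la)^2=\frac{2+\gamma_E-\log 4\pi}{L}+O_\eps(L^{-2+\eps})
\quad\text{for every }\eps>0$$
is \emph{equivalent} to the conjunction of RH, the simplicity of the zeros, and
$b^*\ge1$.

\begin{note}
We do not know whether RH implies $b^*>0$. Under RH, Taylor's formula gives
$|\zeta'(\rho)|\ll\delta_\rho|\rho|^\eps$, so \eqref{bcf} implies
$\sum_{|\gamma|\le T}\delta_\rho^{-b}\ll T^{3b/4}$ for $b\ge2$, and hence
$b^*\ge8/3$. We have not computed $c$. For $d_N$ our theorems give only lower
bounds.
\end{note}

The obstacle to a saving of a power of $\la$ is that zeros of height
$\la^{-c}$ may form large clusters, so that the Gram matrix need not be close
to block diagonal form. We get around this by orthogonalizing one zero at a
time. The process is governed by $2\times2$ matrices, and these can be
controlled through a single prediction error, for which mean square information
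on the zeros is enough.

\section{The prediction error for a finite set of exponents}

We write $s=\sigma+it=\frac12+z$, and $\|F\|$ for the $L^2$ norm on the
critical line with measure $dt/2\pi$. The Laplace transform
$f\mapsto\int f(u)e^{-uz}du$ is an isometry. The images of $L^2(0,\infty)$,
$L^2(-\infty,0)$ and $L^2(0,\ell)$ are denoted $\HH^2$, $\HH^2_-$ and
$\cP_\ell$. Thus $\cP_\ell=\HH^2\cap e^{-\ell z}\HH^2_-$, and its elements are
entire.

We look for a small element of $\cP_\ell$ equal to $1$ at given points. This is
a continuous form of the problem of Grenander and Rosenblatt \cite{Gre}, but we
need uniformity in the points. The product $\Pi$ below plays the part of
B\'aez-Duarte's $\zeta(s)/\zeta(s+\eps)$ \cite{Ba2}, with a shift that varies
from zero to zero. Its correction is in the spirit of the Toeplitz kernel
approach to Beurling--Malliavin theory \cite{MP}.

\begin{lem}\label{interp}
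There is an absolute $\eta_0>0$ with the following property. Let
$z_k=x_k+i\gamma_k$ $(1\le k\le n)$ satisfy $\sum x_k=0$. Let $a_k>0$,
$a_k\ge|x_k|$, and suppose that for some $\eta\le\eta_0$ and all real $t$
$$\sum_k\frac{a_k}{a_k^2+(t-\gamma_k)^2}\le\eta\ell.$$
Then there is $F\in\cP_\ell$ such that $(1-F)/\prod(z-z_k)$ is entire and
$\|F\|^2\le(1+O(\eta))\sum a_k$.
\end{lem}

\begin{proof}
Put
$$B=\prod_k\frac{z-i\gamma_k-a_k}{z-i\gamma_k+a_k},\qquad
\Pi=\prod_k\frac{z-z_k}{z-i\gamma_k+a_k}.$$
If a rational function $R=1-a/z+O(z^{-2})$, with $a$ real, is bounded by $1$ in
$\Real z\ge0$, then $\|1-R\|^2\le\frac1\pi\int\Real(1-R)\,dt=a$. So
$\|1-\Pi\|^2\le\sum a_k$ and $\|1-B\|^2\le2\sum a_k$.

Let $P_B$ be the orthogonal projection onto
$K_B=\HH^2\ominus B\HH^2=\HH^2\cap B\HH^2_-$, and $Q$ the one onto
$e^{-\ell z}\HH^2$. On the line we have $|B'|\le2\eta\ell$. Convolve $B$ with
$\ell J(\ell t)$, where $J$ is a fixed Schwartz function of integral $1$ with
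spectrum in $[-1,1]$. The result $\tilde B$ satisfies $|B-\tilde B|\ll\eta$ and
$Q(\tilde B\HH^2_-)=0$. Therefore $\|Qf\|\ll\eta\|f\|$ for $f\in K_B$.

As $B-1\in K_B$, for small $\eta_0$ we can solve $f-P_BQf=B-1$ in $K_B$, with
$\|f\|\le2\|B-1\|$. Then $p=f-Qf$ belongs to $\cP_\ell$, and
$$p-(B-1)=-(1-P_B)Qf=Bg,\qquad g\in\HH^2,\quad\|g\|\ll\eta\|B-1\|.$$
Define
$$F=1-\Pi\,(1+g)=1-\frac{\Pi}{B}\,(1+p).$$
The first expression shows that $F\in\HH^2$ and $\|F\|\le\|1-\Pi\|+\|g\|$. The
second shows that $e^{\ell z}F\in\HH^2_-$, since $\Pi/B$ is bounded in
$\Real z\le0$ and is $1+O(1/z)$. Finally the entire function $1+p=B(1+g)$ is
divisible by the numerator of $B$, so $1-F$ is divisible by $\prod(z-z_k)$.
\end{proof}

The next lemma is the triangular form familiar from the Schur algorithm and
from the work of Liv\v{s}ic and Potapov. List a finite set of zeros, with
multiplicity, as $\rho_k=\frac12+z_k$, $z_k=x_k+i\gamma_k$, and let $\cM$ be the
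corresponding space of forms. The forms which vanish on the multiples of
$\prod_{j\le k}(w-\rho_j)$, for $k=1,2,\dots$, make a flag in $\cM$. This flag
is invariant under the operator $(\W\mu)(g)=\mu((w-\frac12)g)$, whose diagonal
entries are the $z_k$. From \eqref{pick},
\begin{equation}\label{displ}
G(\W\mu,\nu)+G(\mu,\W\nu)=\mu(1)\overline{\nu(1)}
-\mu(\Theta)\overline{\nu(\Theta)}.
\end{equation}

\begin{lem}\label{triang}
Suppose that $G$ is positive definite on $\cM$. Let $(e_k)$ be a
$G$-orthonormal basis adapted to the flag, and $\alpha_k=e_k(1)$,
$\beta_k=e_k(\Theta)$. Then
$$|\alpha_k|^2-|\beta_k|^2=2x_k,\qquad
\W e_k=z_ke_k+\sum_{j<k}
(\alpha_k\overline{\alpha_j}-\beta_k\overline{\beta_j})\,e_j.$$
The same holds with $\Theta$ replaced everywhere by $\la^{s-1/2}$.
\end{lem}

\begin{proof}
Take $\mu=e_k$, $\nu=e_j$ in \eqref{displ}, and note that $G(e_k,\W e_j)=0$
for $j<k$.
\end{proof}

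\section{A choice of shifts for the zeros of zeta}

Let $T\ge20$, $\Lambda=\log T$, and let $\rho_k=\frac12+x_k+i\gamma_k$ list the
zeros with $|\gamma|\le T$, with multiplicity. By symmetry $\sum x_k=0$. Besides
the Riemann--von Mangoldt formula we use two unconditional results. Selberg's
bound $N(\sigma,T)\ll T^{1-(\sigma-1/2)/4}\log T$, uniform in
$\frac12\le\sigma\le1$ \cite[Theorem 9.19(C)]{Tit}, gives
\begin{equation}\label{selberg}
\sum_k|x_k|\ll T.
\end{equation}
Fujii's theorem \cite[\S9.25]{Tit} gives, for
$S(t)=\frac1\pi\arg\zeta(\frac12+it)$ and $0\le y\le T/2$,
\begin{equation}\label{fujii}
\int_0^T(S(t+y)-S(t))^2\,dt\ll T\log(3+y\Lambda).
\end{equation}

\begin{lem}\label{count}
There are numbers $n_k^*\ge0$ with $\sum n_k^*\ll T\Lambda$ such that, for all
$y>0$,
$$n_k(y):=\#\{j:|\gamma_j-\gamma_k|\le y\}\le n_k^*+O(\Lambda y).$$
\end{lem}

\begin{proof}
For $y\ge1$ we have $n_k(y)\ll\Lambda y$. For each integer $l\ge0$ with
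$y_l=2^l/\Lambda\le2$, let $\nu(t)=\#\{j:|\gamma_j-t|\le2y_l\}$. By
\eqref{fujii}, $\int(\nu-2^l)_+^2\,dt\ll T(1+l)$. Put $n_{k,l}=n_k(y_l)$ if this
exceeds $2^{l+1}$, and $n_{k,l}=0$ otherwise. Since $\nu(t)\ge n_k(y_l)$ for
$|t-\gamma_k|\le y_l$,
$$\sum_kn_{k,l}\le\frac1{2y_l}\int_{\nu>2^{l+1}}\nu^2\,dt
\ll T\Lambda\,(1+l)\,2^{-l}.$$
We may take $n_k^*=2+\sum_ln_{k,l}$.
\end{proof}

\begin{prop}\label{shifts}
If $M/\Lambda$ exceeds an absolute constant, there are $a_k>0$, $a_k\ge|x_k|$,
with
$$\sup_t\sum_k\frac{a_k}{a_k^2+(t-\gamma_k)^2}\le4M,\qquad
\sum_ka_k\le\sum_k|x_k|+O(T\Lambda/M).$$
\end{prop}

\begin{proof}
Maximize
$$\sum_{j,k}\log|a_j+a_k+i(\gamma_j-\gamma_k)|-2M\sum_ka_k$$
under the constraints $a_k\ge|x_k|$. The function tends to $-\infty$ when some
$a_k$ tends to $0$ or to $\infty$, so a maximum exists, with all $a_k>0$. There
$$u_k:=\sum_j\frac{a_j+a_k}{(a_j+a_k)^2+(\gamma_j-\gamma_k)^2}\le M,$$
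with equality whenever $a_k>|x_k|$.

Given $t$, choose $k$ minimizing $|a_k+i(t-\gamma_k)|$. For every $j$,
$$|a_j+a_k+i(\gamma_k-\gamma_j)|\le2\,|a_j+i(t-\gamma_j)|,$$
so the first sum in the statement is at most $4u_k\le4M$.

Let $a$ be the sum of those $a_k$ which exceed $|x_k|$. Symmetrizing, and then
using Lemma \ref{count} and \eqref{selberg}, we get
\begin{align*}
Ma\le\sum_ka_ku_k&=\frac12\sum_{j,k}
\frac{(a_j+a_k)^2}{(a_j+a_k)^2+(\gamma_j-\gamma_k)^2}
\le\sum_{j,k}\frac{4a_k^2}{4a_k^2+(\gamma_j-\gamma_k)^2}\\
&\ll\sum_k(n_k^*+\Lambda a_k)\ll T\Lambda+\Lambda a.
\end{align*}
Hence $a\ll T\Lambda/M$.
\end{proof}

\section{The vectors $k_\mu$}

In this section and the next, $20\le T\le\la^{-c_1}$, where $c_1>0$ is a
sufficiently small absolute constant. In particular $L$ is large. Implied
constants do not depend on $c_1$.

The Mellin transform of $\{\theta/t\}$ is $-\theta^s\zeta(s)/s$, and $(s-1)/s$
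has modulus $1$ on the critical line. So, as in \cite{Bu1}, $D(\la)$ is the
distance from $\chi_1$ to the closed span $\cC_\la$ of the functions
$e^{-uz}Z$, $0\le u\le L$. The function $Z$ belongs to $\HH^2$ and is bounded
for $\sigma\ge\frac12$. The function $\Theta$ is holomorphic in $0<\sigma<3$,
has a double zero at $1$, and satisfies
\begin{equation}\label{theta}
\Theta(s)\Theta(1-s)=1,\qquad
\Theta(s)\ll\la^{\sigma-1/2}|s|^{1/2-\sigma}\quad(\tfrac12\le\sigma\le2).
\end{equation}

Write $F^*(s)=\overline{F(1-\bar s)}$, which equals $\overline{F(s)}$ on the
line. For $\mu\in\cM_T$, acting on the variable $w$, put
$$k_\mu(s)=\mu\Bigl(\frac{1-\Theta(w)/\Theta(s)}{w-s}\Bigr)
=R_0(s)-\frac{R_1(s)}{\Theta(s)},$$
$$R_0(s)=\mu\Bigl(\frac1{w-s}\Bigr),\quad
R_1(s)=\mu\Bigl(\frac{\Theta(w)}{w-s}\Bigr),\quad
\cN=\sup_{|\sigma-1/2|\ge1}(|R_0|+|R_1|).$$
Then $G(\nu,\mu)=\nu(k_\mu^*)$. The $k_\mu^*$ are closed-form substitutes for
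the vectors $Y^\la_{\rho,k}$ of \cite{Bu1}.

\begin{prop}\label{vectors}
For $\mu\in\cM_T$ and $F\in\cP_{L/2}$ we have $\cN\ll T^{O(1)}\|k_\mu\|$ and
$$G(\mu,\mu)=(1+O(\la^{1/2}))\|k_\mu\|^2,\qquad
|\mu(F)|^2\le(1+O(\la^{1/2}))\|F\|^2G(\mu,\mu).$$
The form $G$ is positive definite on $\cM_T$, and
$\Delta(\la,T)\le D(\la)^2+O(\la^{1/2})$.
\end{prop}

\begin{proof}
Apply Cauchy's formula to $k_\mu$ in the strip $-1\le\sigma\le\frac12$, at a
point with $\sigma=-\frac12$. On the left edge $R_0$ contributes nothing, as one
sees by moving that edge to $-\infty$. By \eqref{theta} we get
$R_0\ll\|k_\mu\|+\la\cN$ on $\sigma=-\frac12$. The function
$$R_0(s)\prod_{|\gamma|\le T}
\Bigl(\frac{s-\rho}{s+1+\bar\rho}\Bigr)^{m_\rho}$$
is bounded and holomorphic for $\sigma\ge-\frac12$. The product has modulus $1$
on $\sigma=-\frac12$. On $\sigma=\frac32$ the logarithm of its modulus is
$O(\sum m_\rho/(1+(t-\gamma)^2))=O(\Lambda)$. So
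$R_0\ll T^{O(1)}(\|k_\mu\|+\la\cN)$ on both lines, and hence for
$|\sigma-\frac12|\ge1$. The reflected argument, applied to $\Theta k_\mu$,
gives the same bound for $R_1$. For small $c_1$ the term $\la\cN$ is absorbed.
This proves the bound for $\cN$, and shows that $k_\mu\ne0$ if $\mu\ne0$.

Now let $F$ be holomorphic in $0<\sigma<3$, with $F/\Theta$ holomorphic in
$-2<\sigma<1$. Suppose that $F$ in the strip $\frac12\le\sigma\le2$, and
$F/\Theta$ in the strip $-1\le\sigma\le\frac12$, are bounded and square
integrable on the edges. Then
\begin{equation}\label{repro}
\frac1{2\pi i}\int_{(1/2)}Fk_\mu\,ds=\mu(F)+\frac1{2\pi i}\int_{(2)}FR_0\,ds
-\frac1{2\pi i}\int_{(-1)}\frac F\Theta R_1\,ds.
\end{equation}
Indeed, for evaluation at one point $w$ with $\frac12<\Real w<1$ this is the
residue theorem, and both sides are holomorphic in $0<\Real w<1$. We make four
choices of $F$, using \eqref{theta} each time.

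For $F=k_\mu^*=R_0^*-\Theta R_1^*$, the integrals of $R_0^*R_0$ and $R_1^*R_1$
vanish, so $\|k_\mu\|^2=G(\mu,\mu)+O(\la^{3/2}\cN^2)$.

For $F\in\cP_{L/2}$, the norm of $F$ on $\sigma=-1$ is at most
$\la^{-3/4}\|F\|$, so the right side of \eqref{repro} is
$\mu(F)+O(\la^{3/4}\|F\|\cN)$.

For $F=e^{-uz}Z$ with $0\le u\le L$, we have $\mu(F)=0$, $F\in\HH^2$ and
$F/\Theta=e^{(L-u)z}Z(1-s)\in\HH^2_-$. So the right side is $0$.

For $F=\chi_1$ it is $\mu(\chi_1)+O(\la^{3/2}\cN)$. With the previous case this
gives $|\mu(\chi_1)|\le D(\la)\|k_\mu\|+O(\la^{3/2}\cN)$. As $D(\la)\le1$, all
the assertions follow.
\end{proof}

The opposite inequality holds after a small change in $\la$. Smoothing and
division by $\zeta$ are used in a similar way in \cite{Bu2}.

\begin{prop}\label{upper}
With $\eps=T^{-1/2}$ we have
$D(\la e^{-\eps})^2\le\Delta(\la,T)+O(T^{-1/4})$.
\end{prop}

\begin{proof}
Let $\mu$ be the extremal form, defined by $G(\nu,\mu)=\nu(\chi_1)$ for all
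$\nu\in\cM_T$, and let $E=k_\mu^*$. By Proposition \ref{vectors},
$\|E\|^2=\Delta(\la,T)+O(\la^{1/2})\ll1$ and $\cN\ll T^{O(1)}$. Every $\nu$
annihilates $\chi_1-E$. So
$$H:=\frac{\chi_1-E}{Z}=H_++e^{-Lz}H_-,\qquad
H_+=\frac{\chi_1-R_0^*}{Z(s)},\quad H_-=\frac{R_1^*}{Z(1-s)},$$
is holomorphic for $-1\le\sigma\le2$, $|t|\le T$. The bound
$O(T^{O(1)}|s|)$ holds for $H_+$ when $\sigma\ge2$ or $\sigma=-1$, and for
$H_-$ when $\sigma\le-1$ or $\sigma=2$.

By \cite[Theorem 9.7]{Tit} there is $T'\in[T-1,T]$ with
$1/\zeta(\sigma\pm iT')\ll T^{O(1)}$ for $-1\le\sigma\le2$. The functions
$(s-1)\zeta(s)R_j^*(s)$ are entire, and by the Phragm\'en--Lindel\"of principle
they are $O(\cN(2+|t|)^3)$ in that strip. So $H_\pm\ll T^{O(1)}$ on the two
segments $t=\pm T'$.

Fix a smooth probability density $\varphi$ supported in $]0,1[$, and put
$\phi=\int\varphi(y)e^{-\eps yz}dy$. Then $\phi$ for $\Real z\ge0$, and
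$e^{\eps z}\phi$ for $\Real z\le0$, are bounded by $1$ and are
$O_j((1+\eps|z|)^{-j})$ for every $j$. Let
$$f(u)=\frac1{2\pi i}\int_{1/2-iT'}^{1/2+iT'}\phi H e^{uz}\,ds.$$

For $u<0$ move the segment to $\sigma=2$. The horizontal sides give
$O(T^{-1}/(1+|u|))$. On $\sigma=2$ the term with $H_-$ gives
$O(\la^{3/2}T^{O(1)}e^{3u/2})$. The integral of $\phi H_+e^{uz}$ over the whole
line $\sigma=2$ is zero, and its part $|t|>T'$ is $O(T^{-1}e^{3u/2})$. Thus
$f(u)\ll T^{-1}/(1+|u|)$. For $u>L+\eps$ write the integrand as
$$(e^{\eps z}\phi)\,(H_-+e^{Lz}H_+)\,e^{(u-L-\eps)z}$$
and move to $\sigma=-1$. In the same way $f(u)\ll T^{-1}/(1+u-L-\eps)$.

By Plancherel's theorem, the boundedness of $Z$ and the decay of $\phi$, the
element $Z\int_0^{L+\eps}f(u)e^{-uz}du$ of $\cC_{\la e^{-\eps}}$ is within
$O(T^{-1})$ of $\phi\,(\chi_1-E)$. Therefore
$$D(\la e^{-\eps})\le\|\phi E\|+\|(1-\phi)\chi_1\|+O(T^{-1})
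\le\|E\|+O(\eps^{1/2}).$$
Squaring gives the result.
\end{proof}

\section{The vectors $e_k$ and proof of the main formula}

Order the zeros by increasing $|\gamma|$ and use the notation of Lemma
\ref{triang}. The $e_k$ do not depend on $T$. With sums over
$|\gamma_k|\le T$,
$$\Delta(\la,T)=\sum|e_k(\chi_1)|^2,\qquad
P(T):=\max_{0\ne\mu\in\cM_T}\frac{|\mu(1)|^2}{G(\mu,\mu)}
=\sum|\alpha_k|^2=\sum|\beta_k|^2.$$
We put $\kappa=\kappa(T)=(\Lambda/L)^{1/4}$ in general, and $\kappa=\Lambda/L$
when RH is assumed.

\begin{lem}\label{edge}
We have $P(T)\ll T$ and $\sum|\alpha_k\beta_k|\ll\kappa T$. Under RH,
$P(T)\asymp T\Lambda/L$.
\end{lem}

\begin{proof}
Apply Lemma \ref{interp} with $\ell=L/2$ and the shifts of Proposition
\ref{shifts}. Since $\mu(1)=\mu(F)$, Proposition \ref{vectors} gives
$$P(T)\le\bigl(1+O(M/L)\bigr)\Bigl(\sum|x_k|+O(T\Lambda/M)\Bigr),$$
provided $M/\Lambda$ and $L/M$ are large enough. Take $M=(\Lambda L)^{1/2}$. By
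\eqref{selberg}, $P(T)\ll T$. As $|\alpha_k|^2-|\beta_k|^2=2x_k$ and
$\sum x_k=0$, we also get
$$\sum\min(|\alpha_k|,|\beta_k|)^2=P(T)-\sum|x_k|\ll T(\Lambda/L)^{1/2}.$$
The Cauchy--Schwarz inequality now bounds $\sum|\alpha_k\beta_k|$.

Under RH we have $|\alpha_k|=|\beta_k|$, and $M=\eta_0L/8$ gives
$P(T)\ll T\Lambda/L$. For the lower bound, at least half of the $n_k^*$ in
Lemma \ref{count} are $O(1)$. So we can select $n\gg T\Lambda$ zeros at mutual
distances at least $1/\Lambda$. Let $\mu$ be the sum of the evaluations at these
zeros. We have $G(\rho,\rho)=L+O(\Lambda)$. By Hilbert's inequality \cite{MV},
the matrix $(1/(\gamma-\gamma'))_{\gamma\ne\gamma'}$ of the selected ordinates
has norm at most $\pi\Lambda$. Hence $G(\mu,\mu)\ll nL$, while $\mu(1)=n$.
\end{proof}

For $|s|\le1$ put
$$f_k(s)=e_k\Bigl(\frac1{w-s}\Bigr),\qquad
X_k=1-\sum_{j\le k}\overline{\alpha_j}f_j,\qquad
Y_k=\sum_{j\le k}\overline{\beta_j}f_j.$$
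Then $e_k(\chi_1)=f_k(0)-f_k'(0)$. Evaluating the formula for $\W e_k$ at
$1/(w-s)$ gives
\begin{equation}\label{rec}
f_k=\frac{\alpha_kX_{k-1}+\beta_kY_{k-1}}{\rho_k-s}.
\end{equation}

\begin{lem}\label{growth}
For $|\gamma_k|\le T$ and $|s|\le1$ we have $|X_k|+|Y_k|\ll T^{O(\kappa)}$.
Also $\partial\Delta(\la,T)/\partial L\ll T^{O(\kappa)}$.
\end{lem}

\begin{proof}
By \eqref{rec}, the passage from $(X_{k-1},Y_{k-1})$ to $(X_k,Y_k)$ has matrix
$$1+\frac1{\rho_k-s}\begin{pmatrix}-|\alpha_k|^2&-\overline{\alpha_k}\beta_k\\
\overline{\beta_k}\alpha_k&|\beta_k|^2\end{pmatrix}.$$
Each of $|\alpha_k|^2$, $|\beta_k|^2$ is the sum of their minimum and of a real
number in $[0,1]$. So, up to $O(|\alpha_k\beta_k|/|\rho_k|)$, the matrix is
diagonal with entries $1+x/(\rho_k-s)$, where $-1\le x\le1$. These entries have
modulus $1+O(|\rho_k|^{-2})$. Therefore
$$|X_k|+|Y_k|\ll\exp O\Bigl(\sum_{j\le k}\frac{|\alpha_j\beta_j|}{|\rho_j|}\Bigr).$$
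The sum is $O(\kappa\Lambda)$, by Lemma \ref{edge} on dyadic ranges.

We have $\partial G(\mu,\nu)/\partial L=\mu(\Theta)\overline{\nu(\Theta)}$. So
$-\partial\Delta/\partial L=|\mu(\Theta)|^2$, where
$\mu=\sum\overline{e_k(\chi_1)}\,e_k$ is the extremal form. With $n=\dim\cM_T$
this equals $|Y_n(0)-Y_n'(0)|^2$, and Cauchy's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and of the formula in Theorem
\ref{sharp}]
Let $T_1=\la^{-c_1/2}$ and $\eps=T_1^{-1/2}$. Apply Proposition \ref{upper}
with $\la e^{\eps}$ in place of $\la$. By Lemma \ref{growth}, for small $c_1$,
$$D(\la)^2\le\Delta(\la e^\eps,T_1)+O(T_1^{-1/4})
\le\Delta(\la,T_1)+O(T_1^{-1/4}).$$
With Proposition \ref{vectors} we obtain
$D(\la)^2=\Delta(\la,T_1)+O(\la^{c_1/8})$.

By \eqref{rec} and Lemma \ref{growth}, for $20\le U\le2T_1$ and an absolute $K$,
\begin{equation}\label{dyadic}
\sum_{U/2<|\gamma_k|\le U}\ \max_{|s|\le1}|f_k(s)|^2
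\ll P(U)\,U^{-2+K\kappa(U)}.
\end{equation}
For small $c_1$ the function $U^{-1/2+K\kappa(U)}$ decreases in this range.
Summing over dyadic $U$, we find that $\Delta(\la,T_1)-\Delta(\la,T)$ is
$O(T^{-1+K\kappa})$, and is $O(\Lambda L^{-1}T^{-1+K\kappa})$ under RH. For
$c\le c_1/10$ this proves Theorem \ref{main} and the upper bound in Theorem
\ref{sharp}.

Assume RH. By Lemma \ref{edge} there is an absolute $K_1$ with
$P(K_1T)-P(T)\gg T\Lambda/L$. Let $T<|\gamma_k|\le K_1T$ and
$\mu=\sum_{j<k}\overline{e_j(\chi_1)}\,e_j$, and put
$$X=(X_{k-1}-X_{k-1}')(0)=1-\overline{\mu(1)},\qquad
Y=(Y_{k-1}-Y_{k-1}')(0)=\overline{\mu(\Theta)}.$$
As $\W\mu$ lies in the span of the $e_j$ with $j<k$, \eqref{dyadic} gives
$$G(\W\mu,\mu)=(\W\mu)(\chi_1)
=\mu\Bigl(1-\frac3{2w}+\frac1{2w^2}\Bigr)=\mu(1)+O(1/L).$$
So $|X|^2-|Y|^2=1+O(1/L)$ by \eqref{displ}, and Lemma \ref{growth} yields
$|X|-|Y|\gg T^{-O(\kappa)}$. From \eqref{rec},
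$$e_k(\chi_1)=\frac{\alpha_kX+\beta_kY}{\rho_k}
+O\bigl(|\alpha_k|T^{-2+O(\kappa)}\bigr).$$
Since $|\alpha_k|=|\beta_k|$, we get
$|e_k(\chi_1)|\gg|\alpha_k|T^{-1-O(\kappa)}$ for large $T$. Thus
$$\Delta(\la,K_1T)-\Delta(\la,T)\gg\Lambda L^{-1}T^{-1-O(\kappa)}.$$
Proposition \ref{vectors} now gives the lower bound in Theorem \ref{sharp}, if
$c$ is small. Bounded $T$ is covered because $\Delta$ increases with $T$.
\end{proof}

\section{Blocks of zeros and the asymptotic expansion}

From now on RH is assumed. For a form $\mu$ put
$$r_\mu(u)=\mu(e^{-u(w-1/2)}),\qquad\mu^L(g)=\mu(\la^{w-1/2}g).$$
Let $T$ be large, $\Lambda=\log T$, and $\Lambda^7/L\le h\le\Lambda^{-2}$.
Consider a set of zeros with $|\gamma|\le T$, divided into \emph{blocks} $I$ of
diameter at most $2$ and at mutual distances at least $3h$. Choose a zero
$\rho_I=\frac12+i\gamma_I$ in each block. Let $n_I\ll\log|\gamma_I|$ be the
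total multiplicity of $I$, and $U_I$ the union of the closed discs of radius $h$
centred on $I$. For $\mu=\sum\mu_I$ define
$$\|\mu\|^2=\sum_I\int_0^L|r_{\mu_I}|^2du,\qquad
\|\mu\|_*=\max_I|\gamma_I|\,\|\mu_I\|,$$
and let $\langle\ ,\ \rangle$ be the scalar product of the first norm.

\begin{lem}\label{block}
If $\mu$ is carried by $I$ and $g$ is holomorphic near $U_I$, then
$$|\mu(g)|+|\mu^L(g)|\ll n_I^2L^{-1/2}\|\mu\|\sup_{U_I}|g|.$$
\end{lem}

\begin{proof}
Lemma \ref{interp}, with $\ell=L$ and $a_k=n_I/(\eta_0L)$, gives
$|\mu(1)|\ll n_IL^{-1/2}\|\mu\|$. (This is an inequality of K\'os \cite{Kos};
see also \cite{Erd}.) Apply Lemma \ref{triang} with $\la^{s-1/2}$, for which the
form is $\|\mu\|^2$. As $|\beta_k|=|\alpha_k|$, the same bound holds for
$\mu^L(1)$, and the strictly triangular part of $\W$ has norm
$O(n_I^2/L)\le h/2$. So the resolvent of $\W+\frac12$ has norm at most $2/h$ on
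$\partial U_I$, and Cauchy's formula gives
$\|g(\W+\frac12)\|\le2n_I\sup|g|$. Finally $\mu(g)=\nu(1)$ and
$\mu^L(g)=\nu^L(1)$ for $\nu=g(\W+\frac12)\mu$.
\end{proof}

Define $A$ and $v$ by $G(\mu,\nu)=\langle(1+A)\mu,\nu\rangle$ and
$\mu(\chi_1)=\langle\mu,v\rangle$. The maximum in \eqref{pick}, restricted to
our set of zeros, is $\langle(1+A)^{-1}v,v\rangle$. By Lemma \ref{block},
$\|v_I\|\ll n_I^2L^{-1/2}/|\gamma_I|$.

\begin{prop}\label{almost}
For both norms, $A$ has norm $O(\Lambda^6/(Lh))$, hence at most $\frac12$. The
same holds if $G$ is replaced by the form $\int_0^Lr_\mu\overline{r_\nu}\,du$.
Deleting some blocks changes $\langle(1+A)^{-1}v,v\rangle$ by
$O(\Lambda^4L^{-1}\sum_{\rm deleted}|\gamma_I|^{-2})$.
\end{prop}

\begin{proof}
For $\mu$ carried by $I$ and $\nu$ by $J$ we have
$\langle A\mu,\nu\rangle=q_0(\mu,\nu)+q_1(\mu^L,\nu^L)$, where
\begin{equation}\label{q}
q_0=\frac{\mathbf 1_{I\ne J}}{w+\overline{w'}-1},\qquad
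q_1=\frac{\mathbf 1_{I=J}-1/(V(w)\overline{V(w')})}{w+\overline{w'}-1}.
\end{equation}
For $|\sigma-\frac12|\le h$ and $|t|\le T+1$ we have $|V|\asymp1$ and
$V'\ll\Lambda$. So both kernels are $O(h^{-1}/(1+|\gamma_I-\gamma_J|))$ on
$U_I\times U_J$. By Lemma \ref{block} the corresponding block of $A$ has norm
$O(\Lambda^4(Lh)^{-1}/(1+|\gamma_I-\gamma_J|))$. The bounds for $A$ follow from
Schur's test and
$$\sum_J\frac{1+|\gamma_I/\gamma_J|}{1+|\gamma_I-\gamma_J|}\ll\Lambda^2.$$
For the second form replace $V$ by $1$.

For later use we prove the last assertion with two vectors $v,v'$, and without
using $A=A^*$. Let $x$ and $x'$ solve the compressions of $(1+A)x=v$ and
$(1+A^*)x'=v'$ to the remaining blocks. The vectors $\tilde v=v-(1+A)x$ and
$\tilde v'=v'-(1+A^*)x'$ are carried by the deleted blocks, and
$$\langle(1+A)^{-1}v,v'\rangle-\langle x,v'\rangle
=\langle(1+A)^{-1}\tilde v,\tilde v'\rangle.$$
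It remains to note that $\|\tilde v\|_*\ll\|v\|_*$ and
$\|\tilde v'\|_*\ll\|v'\|_*$.
\end{proof}

On a block reduced to one zero $\rho$, of multiplicity $m$, write
$r_\mu(u)=L^{-1/2}p(u/L)e^{-i\gamma u}$ with $\deg p<m$. Then
$\|\mu\|=\|p\|_{L^2(0,1)}$. The numbers $L^{1/2}\mu(g)$ and $L^{1/2}\mu^L(g)$
are the values at $\xi=1/L$, $y=L$ of
\begin{equation}\label{jets}
\begin{aligned}
\mu_{p,\xi}(g)&=\sum_j\frac{g^{(j)}(\rho)}{j!}(-\xi)^jp^{(j)}(0),\\
\mu^y_{p,\xi}(g)&=e^{-i\gamma y}\sum_j\frac{g^{(j)}(\rho)}{j!}(-\xi)^jp^{(j)}(1).
\end{aligned}
\end{equation}
Let $p_m$ represent $p\mapsto p(0)$. Expanding in Legendre polynomials,
\begin{equation}\label{legendre}
p_m(0)=\sum_{j<m}(2j+1)=m^2,\qquad
p_m(1)=\sum_{j<m}(-1)^j(2j+1)=(-1)^{m-1}m.
\end{equation}
Fixing $T$ and $h$ in Proposition \ref{almost}, we recover the computation of
\cite{Bu1}: $L\Delta(\la,T)\to\sum_{|\gamma|\le T}m_\rho^2/|\rho|^2$. Letting
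$T\to\infty$ gives $LD(\la)^2\to C$, which completes the proof of Theorem
\ref{sharp}.

\medskip
\begin{proof}[Proof of Theorem \ref{expansion}]
Fix $b'\in\,]b,b^*[$. For large $k$ put $T_k=2^{(b'+2)k}$, $h_k=2^{-k}$,
$\xi_k=h_k(\log T_k)^{-7}$ and
$$\cR_k=\{\rho:|\gamma|\le T_k,\ \delta_\rho\ge3h_k\}.$$
Then $\sum_{\rho\notin\cR_k}|\rho|^{-2}\ll2^{-b'k}$.

Take the points of $\cR_k$ as blocks, and treat $\xi$ (complex) and $y$ (real)
as independent variables. On families $p=(p_\rho)$ of polynomials define
\begin{align*}
\langle A(\xi,y)p,p'\rangle&=\xi\,q_0(\mu_{p,\xi},\mu_{p',\bar\xi})
+\xi\,q_1(\mu^y_{p,\xi},\mu^y_{p',\bar\xi}),\\
\langle p,v(\xi)\rangle&=\mu_{p,\bar\xi}(\chi_1),\\
\cF_k(\xi,y)&=\langle(1+A(\xi,y))^{-1}v(\xi),v(\bar\xi)\rangle.
\end{align*}
Here $A$ and $v$ are polynomials in $\xi$. By Markov's inequality,
$|p^{(j)}|\le m(2m^2)^j\|p\|$ on $[0,1]$. So for $|\xi|\le\xi_k$ the forms
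\eqref{jets} are bounded by $2m\|p\|\sup|g|$, the supremum being over the disc
of radius $h_k$. The proof of Proposition \ref{almost} therefore applies, with
$|\xi|$ in place of $1/L$. It shows that $\cF_k$ is holomorphic and bounded for
$|\xi|\le\xi_k$, and that there, uniformly in $y$,
$$\cF_k-\cF_{k-1}\ll k^42^{-b'k}.$$

The coefficient of $\xi^j$ in $\cF_k$ is a trigonometric polynomial in $y$. By
Cauchy's inequality it changes by $O(k^{O(1)}2^{(j-b')k})$ from $k-1$ to $k$. So
for $j<b'$ it converges uniformly to an almost periodic function $\Phi_j(y)$.
The formulae for $\Phi_0$ and $\Phi_1$ follow from \eqref{q} and
\eqref{legendre}.

Given $L$, let $n$ be the largest index with $\xi_n\ge1/L$, and let
$J=\lceil b'\rceil$. Adding the Taylor remainders of the differences
$\cF_k-\cF_{k-1}$, and that of the initial term, we get
\begin{align*}
\cF_n(1/L,L)-\sum_{j<J}\frac{\Phi_j(L)}{L^j}
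&\ll\sum_{k\le n}k^{O(1)}\frac{2^{(J-b')k}}{L^J}
+\sum_{j<J}\sum_{k>n}k^{O(1)}\frac{2^{(j-b')k}}{L^j}\\
&\ll L^{-b'}(\log L)^{O(1)}.
\end{align*}

Finally, divide all the zeros with $|\gamma|\le T_n$ into blocks by linking
those at distance less than $3h_n$. These blocks have diameter less than $1$,
since a unit interval contains $O(\log T_n)$ ordinates, and each point of
$\cR_n$ is a block. By Theorem \ref{sharp} and Proposition \ref{almost},
$$LD(\la)^2=\cF_n(1/L,L)+O(n^42^{-b'n}).$$
This error, and the terms with $j\ge b$, are $O(L^{-b})$.
\end{proof}

\section{Small gaps, oscillation, and completion of the proof}

Theorems \ref{sharp} and \ref{expansion} show that the upper limit in Theorem
\ref{rate} is at most $-\min(1,b^*)$. The two propositions of this section
give the rest of that theorem. For a given $\la$, a close pair of zeros may
either raise or lower $D(\la)$. We obtain a definite sign by integrating in $L$,
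which produces the logarithm of a Gram determinant.

\begin{prop}
If $0<b<1$ and $LD(\la)^2=C+O(L^{-b})$, then $b^*\ge b$.
\end{prop}

\begin{proof}
Choose $t_j\in[j,j+1]$ at distance $\gg1/\log(j+2)$ from all ordinates. As blocks
take the non-empty sets of zeros with $t_j<\gamma<t_{j+1}$, and their conjugates.
For such a block put $L_I=(j+1)^{1/3}$. Let $\delta_I$ be the least distance
between two of its points, with $\delta_I=2$ if it has only one. For forms
carried by $I$ define
$$E_I(L;g)=\max\frac{|\mu(g)|^2}{\int_0^L|r_\mu|^2du},\qquad
d_I(L)=E_I(L;\chi_1)-\frac1L\sum_{\rho\in I}\frac{m_\rho^2}{|\rho|^2}.$$
For fixed $I$, Proposition \ref{almost} and \eqref{jets} give
$d_I(L)=O(L^{-2})$. Use Theorem \ref{sharp} and Proposition \ref{almost} with
$T=t_{\lfloor L^3\rfloor}$ and $h=\Lambda^{-2}$. The hypothesis then gives, for
every fixed $H$,
\begin{equation}\label{sumd}
\sum_{|\gamma_I|>H,\ L_I\le L}d_I(L)\ll L^{-1-b}.
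\end{equation}

\emph{A determinant.} Let $e^{-\tau_I(L)}$ be the Gram determinant in
$L^2(0,1)$ of the functions $p(u)e^{-i\gamma Lu}$, where $\rho\in I$ and $p$
runs over the orthonormal Legendre polynomials of degree less than $m_\rho$. The
Gram determinant of the $u^ke^{-i\gamma u}$ on $[0,L]$ has logarithmic
derivative $\max|r_\mu(L)|^2/\int_0^L|r_\mu|^2$. This is $E_I(L;1)$, by the
symmetry $r(u)\mapsto\overline{r(L-u)}$. After rescaling,
$$-\tau_I'(L)=E_I(L;1)-\frac1L\sum_{\rho\in I}m_\rho^2.$$
We have $\tau_I\ge0$ by Hadamard's inequality, and $\tau_I(\infty)=0$. The
determinant is at most any of its principal $2\times2$ minors, so
$e^{-\tau_I}\le(L\delta_I)^2/12$ if $I$ has at least two points. Put
$$y_I(L)=\int_L^\infty\min\Bigl(1,\frac1{u\delta_I}\Bigr)\frac{du}u
=\log^+\frac1{L\delta_I}+\min\Bigl(1,\frac1{L\delta_I}\Bigr).$$
Then
\begin{equation}\label{tau1}
\tau_I(L)\ge y_I(L)\ge1\qquad(1\le L\le1/\delta_I).
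\end{equation}
We also claim that, with a sum over ordered pairs in $I$,
\begin{equation}\label{tau2}
\tau_I(L)=\sum_{\rho\ne\rho'}m_\rho m_{\rho'}
\log^+\frac1{L|\gamma-\gamma'|}+O(n_I^3).
\end{equation}

To see this, order the functions $u^ke^{-i\gamma Lu}$ by zero and then by $k$.
Their Gram determinant on $[0,1]$ is the product of the squared distances from
each to the span of its predecessors. After multiplication by a character, the
function is $u^k$ and its predecessors span the kernel of $Q(d/du)$. Here
$Q(X)=X^k\prod(X-i\omega_j)$, and the $\omega_j$ are the numbers
$L(\gamma-\gamma')$ for the earlier zeros, with multiplicity. So the distance is
$k!\prod|\omega_j|$ times the least norm of a solution of $Q(d/du)f=1$.

This least norm is $e^{O(n_I^2)}\prod\max(1,|\omega_j|)^{-1}$. For the upper
bound, first invert the factors with $|\omega_j|>1$ on constants. Then invert
the others by integration from $0$, which does not increase the supremum on
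$[0,1]$. For the lower bound, take $\varphi=u^{n_I}(1-u)^{n_I}$, write
$\int\varphi=\int f\,Q(-d/du)\varphi$, and use Markov's inequality. The passage
from monomials to Legendre polynomials changes the determinant by a factor
$e^{O(n_I^3)}$, by the case of a single zero. This proves \eqref{tau2}.

\emph{The weight $\chi_1$.} For large $|\gamma_I|$ and $L\ge L_I$ we have
\begin{equation}\label{weight}
|\rho_I|^2d_I(L)=-\tau_I'(L)+O\Bigl(\frac{|\gamma_I|^{-1/2}}L
\min\Bigl(1,\frac1{L\delta_I}\Bigr)\Bigr).
\end{equation}
Indeed $\chi_1/\chi_1(\rho_I)=1+O(1/|\gamma_I|)$ within distance $1$ of $I$.
Take $T=|\gamma_I|+2$. If $L\delta_I\le|\gamma_I|^{1/4}$, Lemma \ref{block} with
$h=\Lambda^{-2}$ bounds the error by $O(\Lambda^4/(L|\gamma_I|))$, which
suffices.

Otherwise split $I$ into single zeros, take $h=\delta_I\Lambda^{-2}/3$, and apply
Proposition \ref{almost} to the form $\int_0^L|r_\mu|^2$. It gives
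$$E_I(L;g)=\|v_g\|^2+\langle A'v_g,v_g\rangle,\qquad
\|A'\|\ll\Lambda^8/(L\delta_I),$$
where $v_g$ represents $\mu\mapsto\mu(g)$. Compare $g=\chi_1/\chi_1(\rho_I)$ with
$g=1$. The second terms differ by $O(\Lambda^{O(1)}/(L^2\delta_I|\gamma_I|))$.
By \eqref{jets}, the first term is
$L^{-1}\sum m_\rho^2|g(\rho)|^2+O(\Lambda^{O(1)}/(L^2|\gamma_I|))$ in both cases.
This proves \eqref{weight}.

\emph{Integration.} Put $\eta=(1-b)/4$. If $H$ is large, \eqref{weight} gives,
for $|\gamma_I|>H$ and $L_I\le L'\le L''$,
$$|\rho_I|^2\int_{L'}^{L''}d_I(L)\,dL\ \ge\
(\tau_I-\eta y_I)(L')-(\tau_I-\eta y_I)(L'').$$
By \eqref{tau2} the right side is always at least $-O(n_I^3)$. Integrate
\eqref{sumd} from $L_0$ to $L''$. The blocks with $L_I>L_0$ contribute at least
$-O(L_0^{-2})$ in total. The other blocks are finite in number, so we may let
$L''\to\infty$ and obtain
$$\sum_{|\gamma_I|>H,\ L_I\le L_0}|\rho_I|^{-2}(\tau_I-\eta y_I)(L_0)
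\le O(L_0^{-b}).$$
Let $\Sigma(L)$ be the sum of $|\rho_I|^{-2}$ over the blocks with
$|\gamma_I|>H$ and $L\delta_I\le1$. It is bounded. By \eqref{tau1} and
$\tau_I\ge0$, the last inequality implies
$$\Sigma(L_0)\le O(L_0^{-b})+\frac{2\eta}{L_0}\int_0^{L_0}\Sigma(L)\,dL.$$
So $\sup_{L\le X}L^b\Sigma(L)$ is at most $O(1)$ plus half of itself, uniformly
in $X$. Hence $\Sigma(L)\ll L^{-b}$, and
$\sum|\rho_I|^{-2}\delta_I^{-b'}$ converges for every $b'<b$. For $\rho\in I$
we have $\delta_\rho\gg\min(\delta_I,1/\log|\gamma_I|)$. H\"older's inequality
absorbs the factor $n_I\ll\log|\gamma_I|$, and $b^*\ge b$ follows.
\end{proof}

The last step uses three published numerical results. Here
$\gamma_1=14.134\ldots$ and $\gamma_{500}=811.18\ldots$ denote the first and the
five hundredth positive ordinates.
\begin{itemize}
\item The first $500$ positive ordinates satisfy no non-trivial linear relation
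with integer coefficients of modulus at most $10^5$ (Best and Trudgian
\cite[Appendix A]{BT}).
\item The zeros with $|\gamma|\le10^8$ are simple \cite{LRW}.
\item For $t\ge2$, $|N(t)-\frac t{2\pi}\log\frac t{2\pi e}-\frac78|
\le0.137\log t+0.443\log\log t+1.588$ (Rosser \cite{Ros}).
\end{itemize}

\begin{prop}
The quantity $L\,(LD(\la)^2-C)$ has no finite limit.
\end{prop}

\begin{proof}
Let $\Psi(u)=\sum c_\rho e^{i\gamma u}$. We have
$c_{\bar\rho}=\overline{c_\rho}$ and $|c_\rho|=m_\rho/|\rho|$. So $\Psi$ is
real, and the series converges in $L^2(L,L+1)$, uniformly in $L$. We first show
that
\begin{equation}\label{local}
L^2\bigl(D(\la)^2-D(\la/e)^2\bigr)=\int_L^{L+1}\Psi(u)^2du+o(1).
\end{equation}

Take $T=L^3$ and $h=\Lambda^{-2}$, and form blocks by linking zeros at distance
less than $3h$. Let $\mu,\mu'$ be the extremal forms for $\la$ and $\la/e$, and
$G,G'$ the two Hermitian forms. With $\Theta_u=e^{-u(w-1/2)}/V(w)$,
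$$\Delta(\la,T)-\Delta(\la/e,T)=(G'-G)(\mu,\mu')
=\int_L^{L+1}\mu(\Theta_u)\overline{\mu'(\Theta_u)}\,du.$$
By Proposition \ref{almost}, $\|\mu-v\|_*=o(L^{-1/2})$, so
$\|\mu_I\|\ll n_I^2L^{-1/2}/|\gamma_I|$. Integrate in $u$ first and then apply
Lemma \ref{block}. The part of $L\mu(\Theta_u)$ coming from $|\gamma_I|>H$ has
squared norm in $L^2(L,L+1)$
$$\ll\sum_{|\gamma_I|,|\gamma_J|>H}
\frac{n_I^4n_J^4}{|\gamma_I\gamma_J|(1+|\gamma_I-\gamma_J|)}\ll H^{-1/2}.$$
Each fixed zero is a block for large $L$. By \eqref{jets} and \eqref{legendre}
it contributes $\overline{c_\rho}\,e^{-i\gamma u}+o(1)$. So
$L\mu(\Theta_u)-\Psi(u)\to0$ in $L^2(L,L+1)$, and likewise for $\mu'$. With
Theorem \ref{sharp} this proves \eqref{local}.

If the limit in the statement existed, \eqref{local} would give
$\int_L^{L+1}\Psi^2\to C$. As $2\gamma_1\notin2\pi\mathbb Z$, the Fourier
coefficient of $\Psi^2$ at the frequency $2\gamma_1$ would vanish:
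$$\sum_{\gamma+\gamma'=2\gamma_1}c_\rho c_{\rho'}=0.$$
The term $\gamma=\gamma'=\gamma_1$ has modulus
$1/(\frac14+\gamma_1^2)>0.0049$. In every other term one of
$|\gamma|,|\gamma'|$ exceeds $\gamma_{500}$, by \cite{BT}, so both exceed $782$.
These terms contribute at most $\sum_{|\gamma|>782}m_\rho^2/\gamma^2$ in
modulus. Rosser's bound gives $N(t)\le\frac t{2\pi}\log\frac t{2\pi}$ for
$t\ge782$, and $m_\rho\le\log|\gamma|$ for $|\gamma|>10^8$. So this sum is at
most
$$\frac2\pi\int_{782}^\infty\frac{\log(t/2\pi)}{t^2}\,dt
+\frac2\pi\int_{10^8}^\infty\frac{\log^2t}{t^2}\,dt<0.0048.$$
This contradiction proves the proposition, and with it Theorem \ref{rate}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba1} L.~B\'aez-Duarte, \emph{A class of invariant unitary operators},
Adv. Math. {\bf 144} (1999), 1--12.

\bibitem{Ba2} L.~B\'aez-Duarte, \emph{A strengthening of the Nyman--Beurling
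criterion for the Riemann hypothesis}, Rend. Lincei Mat. Appl. {\bf 14} (2003),
5--11.

\bibitem{Bal} L.~B\'aez-Duarte, M.~Balazard, B.~Landreau and E.~Saias,
\emph{Notes sur la fonction $\zeta$ de Riemann 3}, Adv. Math. {\bf 149} (2000),
130--144.

\bibitem{BR} M.~Balazard and A.~de~Roton, \emph{Sur un crit\`ere de
B\'aez-Duarte pour l'hypoth\`ese de Riemann}, Int. J. Number Theory {\bf 6}
(2010), 883--903; arXiv:0812.1689.

\bibitem{BT} D.~G.~Best and T.~S.~Trudgian, \emph{Linear relations of zeroes of
the zeta-function}, Math. Comp. {\bf 84} (2015), 2047--2058; arXiv:1209.3843.

\bibitem{BCF} S.~Bettin, J.~B.~Conrey and D.~W.~Farmer, \emph{An optimal choice
of Dirichlet polynomials for the Nyman--Beurling criterion}, Proc. Steklov Inst.
Math. {\bf 280} (2013), suppl.~2, 30--36; arXiv:1211.5191.

\bibitem{Beu} A.~Beurling, \emph{A closure problem related to the Riemann
zeta-function}, Proc. Nat. Acad. Sci. {\bf 41} (1955), 312--314.

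\bibitem{Bu1} J.-F.~Burnol, \emph{A lower bound in an approximation problem
involving the zeros of the Riemann zeta function}, Adv. Math. {\bf 170} (2002),
56--70; arXiv:math/0103058.

\bibitem{Bu2} J.-F.~Burnol, \emph{Two complete and minimal systems associated
with the zeros of the Riemann zeta function}, J. Th\'eor. Nombres Bordeaux
{\bf 16} (2004), 65--94; arXiv:math/0203120.

\bibitem{Erd} T.~Erd\'elyi, \emph{Inequalities for exponential sums},
arXiv:1602.02315.

\bibitem{Gre} U.~Grenander and M.~Rosenblatt, \emph{An extension of a theorem of
G.~Szeg\"o and its application to the study of stochastic processes}, Trans.
Amer. Math. Soc. {\bf 76} (1954), 112--126.

\bibitem{Kos} G.~K\'os, \emph{Two Tur\'an type inequalities}, Acta Math. Hungar.
{\bf 119} (2008), 219--226.

\bibitem{LRW} J.~van de Lune, H.~J.~J.~te Riele and D.~T.~Winter, \emph{On the
zeros of the Riemann zeta function in the critical strip. IV}, Math. Comp.
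{\bf 46} (1986), 667--681.

\bibitem{MP} N.~Makarov and A.~Poltoratski, \emph{Beurling--Malliavin theory for
Toeplitz kernels}, Invent. Math. {\bf 180} (2010), 443--480.

\bibitem{MV} H.~L.~Montgomery and R.~C.~Vaughan, \emph{Hilbert's inequality},
J. London Math. Soc. (2) {\bf 8} (1974), 73--82.

\bibitem{Nym} B.~Nyman, \emph{On the one-dimensional translation group and
semi-group in certain function spaces}, Thesis, Uppsala, 1950.

\bibitem{Ros} J.~B.~Rosser, \emph{Explicit bounds for some functions of prime
numbers}, Amer. J. Math. {\bf 63} (1941), 211--232.

\bibitem{Tit} E.~C.~Titchmarsh, \emph{The theory of the Riemann zeta-function},
2nd ed., revised by D.~R.~Heath-Brown, Oxford University Press, 1986.

\end{thebibliography}
\end{document}
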